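\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,booktabs,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\ceil}[1]{\left\lceil #1 \right\rceil}
\newcommand{\paren}[1]{\left( #1 \right)}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mcC}{\mathcal{C}}

\title{On the Hamming bound for nonbinary codes}
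\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every prime power $q \ge 3$ and every fixed $t \ge 1$, a $q$-ary linear code of length $n$ and distance $2t+2$ has $O(n^{-\gamma} H_q(n,t))$ codewords, where $H_q(n,t)$ is the Hamming bound and $\gamma = \gamma(q,t) > 0$. To our knowledge, a power saving was previously known only for distance $4$, where it is the Ellenberg--Gijswijt bound for caps. We also show that over any alphabet with at least three letters, no additive checksum of fixed even distance at least $4$ comes within a constant factor of the Hamming bound. Finally, we disprove a conjecture of Dong, Mani, and Zhao on the number of codes with a given length and distance.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be an alphabet of $q$ letters. We call $\mcC \subseteq \Sigma^n$ a \emph{code of length $n$ and distance $d$} if no two distinct words of $\mcC$ differ in fewer than $d$ positions, and we write $A_q(n,d)$ for the size of the largest one. When $d \in \set{2t+1,2t+2}$, the balls of radius $t$ around the codewords are disjoint. This gives the \emph{Hamming bound}
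\[
\abs{\mcC} \le H_q(n,t) := \frac{q^n}{V_q(n,t)}, \qquad \text{where } V_q(n,t) := \sum_{i=0}^t \binom ni (q-1)^i .
\]
For fixed $q$ and $t$, this bound has order $q^n/n^t$. Is that the correct order of magnitude?

For $q = 2$ the answer is yes, by the BCH construction. For larger alphabets this is an old problem, even for linear codes (subspaces of $\FF_q^n$); see Yekhanin and Dumer~\cite{YD04} for its history. Nonbinary BCH codes have size of order $q^n/n^{\ceil{(d-2)(q-1)/q}}$, and in characteristic greater than $d-3$ the linear codes of~\cite{YD04} have size $q^n/n^{d-3+1/(d-2)+o(1)}$. Yekhanin~\cite{Yek26} recently found nonlinear codes of size $q^n/n^{d-3+o(1)}$ over every alphabet.

Much less is known about upper bounds. Dong, Mani, and Zhao~\cite{DMZ23}, who use $H_q(n,t)$ in place of $A_q(n,2t+1)$ when counting codes, point out the lack of any improvement on the Hamming bound for $t$ below a small multiple of $\sqrt n$. For linear codes, the one distance at which the exponent has been improved is $d=4$. There the columns of a parity check matrix form a cap, and a power saving for $q \ge 3$ follows from the work of Croot, Lev, and Pach~\cite{CLP17} and Ellenberg and Gijswijt~\cite{EG17}. Bennett~\cite{Ben19} extended their method to larger distances, but the resulting bounds were superseded by those of Tait and Won~\cite{TW21}, which have the same exponent as the Hamming bound. We know of no power saving for any $q$ and any fixed $d \ge 5$.

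We obtain one for every nonbinary field and every even distance. We also treat two wider classes of codes. An \emph{additive code} is an additive subgroup of $\FF_q^n$. A \emph{checksum} is a map $h \colon \Sigma^n \to G$ to a finite abelian group of the form
\[
h(x) = h_1(x_1) + \dots + h_n(x_n),
\]
where the maps $h_i \colon \Sigma \to G$ are arbitrary. It has \emph{distance $d$} if each of its fibers is a code of distance $d$. The syndrome map of a linear code is an example. A checksum of distance $2t+2$ is injective on balls of radius $t$, so for checksums the Hamming bound reads $\abs{G} \ge V_q(n,t)$.

\begin{theorem}\label{t:main}
Fix integers $q \ge 3$ and $t \ge 1$.
\begin{enumerate}
\item[(a)] Suppose that $q$ is a power of a prime $p$. There is a constant $\rho_p(t) > t$ such that every linear or additive code $\mcC \subseteq \FF_q^n$ of distance $2t+2$ satisfies
\[
\abs{\mcC} = O\paren{q^n / n^{\rho_p(t)}}.
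\]
\item[(b)] Suppose that $q$ is a prime power. For every $K>0$ there is $\gamma > 0$ such that every code in $\FF_q^n$ of distance $2t+2$ that is a union of cosets of an additive subgroup of index at most $n^K$ has size $O(n^{-\gamma} H_q(n,t))$.
\item[(c)] For every $K>0$ and all sufficiently large $n$, every checksum $h \colon \Sigma^n \to G$ of distance $2t+2$ satisfies $\abs{G} > K V_q(n,t)$.
\end{enumerate}
\end{theorem}

The exponent in (a) is explicit. It is given by
\begin{equation}\label{eq:rho}
\frac1{\rho_p(t)} := \min_{0 \le s \le p-1} \max\set{ \phi_p(s),\ \frac1t\, \phi_p\paren{\frac{p-1-s}{2}} },
\qquad
\phi_p(s) := \inf_{0<u\le 1} \log_p \frac{1+u+\dots+u^{p-1}}{u^s}.
\end{equation}
The gain is small. For instance, $\rho_2(2)$ and $\rho_3(2)$ are a little above $2.01$, and in general we show that $\rho_p(t) - t = \Omega_p(1/(t\log^2 (2t)))$. It is nevertheless best possible for additive quaternary codes of distance $4$ (Remark~\ref{r:sharp}). Neither the restriction to $q \ge 3$ nor the restriction to even distance can simply be dropped, since the order of the Hamming bound is attained by binary BCH codes, by Hamming codes, and by ternary BCH codes of distance $5$.

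Part (a) improves the exponent $1/t$ in the bound of Tait and Won for point sets with every $2t+1$ points in general position. It also improves the coefficient $t$ in the quantum Hamming bound $n-k \ge t\log_2 n - O(1)$ for stabilizer codes of even distance.

\begin{cor}\label{c:apps}
Fix $t \ge 1$.
\begin{enumerate}
\item[(a)] Fix a power $q \ge 3$ of a prime $p$. A subset of $\FF_q^r$ in which every $2t+1$ points are affinely independent has size $O(q^{r/\rho_p(t)})$.
\item[(b)] Every $[[n,k,2t+2]]$ qubit stabilizer code with $k \ge 1$, degenerate or not, satisfies $n-k \ge \rho_2(t) \log_2 n - O(1)$.
\end{enumerate}
\end{cor}

The main part of Theorem~\ref{t:main} is (a). With three letters available, changing a coordinate from $0$ to $1$ and then from $1$ to $2$ is the same as changing it from $0$ to $2$. We use this to turn a code of even distance into an induced matching in a bipartite Cayley graph on the group $G$ of syndromes. If the code is close to the Hamming bound, then the matching covers a large part of $G$. The generating set has only about $\abs{G}^{1/t}$ elements, so for $t \ge 2$ it is much too small for the bounds on caps or on tricolored sum-free sets~\cite{BCC17} to apply. Instead we use the rank lemma of Croot, Lev, and Pach in an unbalanced way. Even a set of this size supports a polynomial whose degree is a constant fraction below the maximum, and this is enough to save a power of $\abs{G}$ in the rank. See Section~\ref{sec:matching} for the reduction and the statements of the bounds on induced matchings, and Section~\ref{sec:proofs} for their proofs.

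For (c) we replace the polynomial method by a Fourier-analytic regularity argument of the kind introduced by Green~\cite{Gre05}. The case $t=1$ follows from Green's arithmetic removal lemma. The case $t=2$ is close to the results of Conlon, Fox, Sudakov, and Zhao~\cite{CFSZ21} and of Prendiville~\cite{Pre22} on five-variable equations in dense Sidon sets.

Our arguments do not reach odd distances, and so they leave the question of~\cite{DMZ23} about $A_q(n,2t+1)$ open. They also do not reach arbitrary codes. By~\cite{Yek26}, there is no power saving for arbitrary codes when $t=1$, but we expect a qualitative saving to persist.

\begin{conj}
For all fixed $q \ge 3$ and $t \ge 1$, one has $A_q(n,2t+2) = o(H_q(n,t))$.
\end{conj}

Our second result concerns the number $N_q(n,d)$ of codes of length $n$ and distance $d$. Extending work of Balogh, Treglown, and Wagner~\cite{BTW16}, Dong, Mani, and Zhao~\cite{DMZ23} proved that $N_q(n,2t+1) \le 2^{(1+o(1))H_q(n,t)}$ over nearly the whole range of $t$. They conjectured that, up to a constant factor, the Hamming bound can be replaced by the true maximum.

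\begin{conj}[{\cite[Conjecture 1.2]{DMZ23}}]\label{c:dmz}
Fix $\eps>0$. If $d < (1-1/q-\eps)n$, then $N_q(n,d) = 2^{O(A_q(n,d))}$.
\end{conj}

We show that this fails over every alphabet and at every relative distance.

\begin{theorem}\label{t:count}
Fix an integer $q \ge 2$.
\begin{enumerate}
\item[(a)] For all $0<\delta<1-1/q$ and $\eps>0$ there is $\gamma>0$ such that, with $d = \ceil{\delta n}$,
\[
N_q(n,d) \ge n^{\gamma A_q(n,d)}
\]
for all $n$ outside a set of upper density at most $\eps$.
\item[(b)] For all integers $n$ and $1 \le k \le n/2$, there is $d<2k$ such that
\[
N_q(n,d) \ge n^{(2k/(eqn))^2 A_q(n,d)}.
\]
\end{enumerate}
\end{theorem}

Taking $k = \lfloor n/(\log n)^{1/3}\rfloor$ in (b) gives counterexamples with $d = o(n)$ at every large length. The proof, in Section~\ref{sec:count}, is short and independent of the rest of the paper.

\textit{Remarks about notation.} Implied constants may depend on all the parameters that have been fixed, such as $q$, $t$, and $K$. Logarithms without a base are natural. We write $[m] = \set{1,\dots,m}$, and $\EE$ denotes a uniform average. For $e \in \set{0,\dots,p-1}^r$ we write $x^e = x_1^{e_1}\cdots x_r^{e_r}$ and $\abs{e} = e_1+\dots+e_r$.

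\section{Induced matching argument}\label{sec:matching}

In this section we reduce Theorem~\ref{t:main} to two statements about the following configuration.

\begin{definition*}
Let $G$ be a finite abelian group. An \emph{induced system of order $m$} in $G$ consists of a nonempty set $Z \subseteq G$ and elements $a_i,b_i,c_i \in G$ for $i \in [m]$, with $a_i + c_i = b_i$, such that for all $z,z' \in Z$ and $i,j,k \in [m]$,
\begin{equation}\label{eq:induced}
z + a_j + c_k = z' + b_i \quad\Longrightarrow\quad z = z' \text{ and } i=j=k.
\end{equation}
\end{definition*}

Given an induced system, put
\begin{equation}\label{eq:PR}
P = \set{z + a_i : z \in Z,\ i \in [m]}, \qquad R = \set{z + b_i : z \in Z,\ i \in [m]}.
\end{equation}
The cases $k=i$ and $k=j$ of~\eqref{eq:induced} show that $\abs{P} = \abs{R} = m\abs{Z}$, and the case $j=i$ shows that $c_1,\dots,c_m$ are distinct. Consider the bipartite graph on two copies of $G$ that joins $x$ to $x+c_k$ for every $k$. By~\eqref{eq:induced}, the edges between $P$ and $R$ are exactly the pairs $(z+a_i,z+b_i)$, so they form an induced matching.

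The next two lemmas limit the size of this matching. The first gives parts (a) and (b) of Theorem~\ref{t:main}, and the second gives part (c).

\begin{lemma}[Induced matchings I]\label{lem:rank}
Let $p$ be a prime and let $0 \le s \le p-1$. Every induced system in $\FF_p^r$ of order $m \ge 2p^{r\phi_p(s)}$ satisfies
\[
m\abs{Z} \le 4p^{r\phi_p((p-1-s)/2)}.
\]
\end{lemma}

\begin{lemma}[Induced matchings II]\label{lem:fourier}
Fix $t \ge 1$ and $0<\eps \le 1$, and let $m$ be sufficiently large. Consider an induced system of order $m$ in an abelian group $G$ with $\abs{G} \le m^t/\eps$. If the sums $\sum_{i \in U} c_i$ over the $t$-element sets $U \subseteq [m]$ are distinct, then $m\abs{Z} < \eps\abs{G}$.
\end{lemma}

Both are proved in Section~\ref{sec:proofs}. To apply them, name three distinct letters of $\Sigma$ as $0,1,2$. (These are only labels, even when $\Sigma$ is a field.) Given a checksum $h$, set
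\[
a_i = h_i(1)-h_i(0), \qquad b_i = h_i(2)-h_i(0), \qquad c_i = h_i(2)-h_i(1)
\]
for $i \in [n]$, so that $a_i+c_i=b_i$. Let $m = \floor{n/t}$, and choose disjoint $m$-element sets $I_1,\dots,I_t \subseteq [n]$ with $I_1=[m]$. Let $\mathcal T$ be the family of the $m^{t-1}$ sets that consist of one element from each of $I_2,\dots,I_t$, so that $\mathcal T=\set{\emptyset}$ when $t=1$. For $T \in \mathcal T$ write $a_T = \sum_{l \in T} a_l$.

\begin{lemma}\label{lem:words}
Let $T,T' \in \mathcal T$ and $i,j,k \in [m]$. Unless $T=T'$ and $i=j=k$, there are distinct words $x,y \in \Sigma^n$ that differ in at most $2t+1$ positions and satisfy
\[
h(x)-h(y) = a_T + a_j + c_k - a_{T'} - b_i .
\]
\end{lemma}

\begin{proof}
Let $x$ have the letter $1$ on $T$, and let $y$ have the letter $1$ on $T'$. Fill in the positions $i,j,k$ according to the table, and put the letter $0$ in every position not yet assigned.
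\[
\begin{array}{lcccc}
\toprule
\text{case} & \text{positions} & x & y & \text{contribution to } h(x)-h(y)\\
\midrule
i,j,k \text{ distinct} & (j,k,i) & (1,2,0) & (0,1,2) & a_j+c_k-b_i\\
j=k\ne i & (j,i) & (2,0) & (0,2) & b_j-b_i\\
k=i\ne j & (j,i) & (1,0) & (0,1) & a_j-a_i\\
j=i\ne k & (k,i) & (2,1) & (1,2) & c_k-c_i\\
i=j=k & i & 0 & 0 & 0\\
\bottomrule
\end{array}
\]
In each case the last column equals $a_j+c_k-b_i$, while the positions outside $I_1$ contribute $a_T-a_{T'}$. The two words differ in at most $3+2(t-1)$ positions, and they coincide only if $T=T'$ and $i=j=k$.
\end{proof}

We now deduce the main theorem. The few facts about $\phi_p$ that we need are collected in Lemma~\ref{lem:phi}.

\begin{proof}[Proof of Theorem~\ref{t:main}(a) and (b)]
Let $q$ be a power of $p$. Let $\mcC \subseteq \FF_q^n$ be a nonempty code of distance $2t+2$ that is a union of cosets of an additive subgroup $L$. The quotient map $h \colon \FF_q^n \to \FF_q^n/L \cong \FF_p^r$ is a checksum. Put $Y = h(\mcC)$, so that $\mcC = h^{-1}(Y)$ and $\abs{Y}/p^r = \abs{\mcC}/q^n$.

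Suppose that $v,v' \in Y$ and
\[
v + a_T + a_j + c_k = v' + a_{T'} + b_i .
\]
We claim that $T=T'$ and $i=j=k$, and hence that $v=v'$. If not, take $x,y$ from Lemma~\ref{lem:words} and a codeword $w$ with $h(w)=v$. Then $h(w+x-y)=v'$, so $w+x-y$ is a different codeword within distance $2t+1$ of $w$, a contradiction. It follows that $Z = \set{v+a_T : v \in Y,\ T \in \mathcal T}$ has $\abs{Y}m^{t-1}$ elements and forms an induced system of order $m$ with $(a_i,b_i,c_i)_{i\in[m]}$. By Lemma~\ref{lem:rank}, for each $s\in[0,p-1]$,
\begin{equation}\label{eq:either}
m < 2p^{r\phi_p(s)} \qquad\text{or}\qquad m^t\abs{Y} \le 4p^{r\phi_p((p-1-s)/2)}.
\end{equation}

For (a), take $L=\mcC$, so that $\abs{Y}=1$, and let $s$ attain the minimum in~\eqref{eq:rho}. Each alternative in~\eqref{eq:either} gives $m \le 4p^{r/\rho_p(t)}$. Thus
\[
\abs{\mcC} = \frac{q^n}{p^r} \le q^n\paren{\frac{4}{\floor{n/t}}}^{\rho_p(t)},
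\]
and $\rho_p(t)>t$ by Lemma~\ref{lem:phi}.

For (b), we have $p^r \le n^K$. By Lemma~\ref{lem:phi}, we may fix $s>0$ so small that $K\phi_p(s)<1$, and then $\gamma := 1-\phi_p((p-1-s)/2)$ is positive. The first alternative in~\eqref{eq:either} fails for large $n$. Since the $c_i$ are distinct, $p^r \ge m$, and so the second alternative yields
\[
\frac{m^t\abs{\mcC}}{q^n} = \frac{m^t\abs{Y}}{p^r} \le 4p^{-\gamma r} \le 4m^{-\gamma}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(c)]
Let $h \colon \Sigma^n \to G$ have distance $2t+2$. By Lemma~\ref{lem:words}, the equation $a_T+a_j+c_k = a_{T'}+b_i$ forces $T=T'$ and $i=j=k$. Hence $Z=\set{a_T : T \in \mathcal T}$ gives an induced system with $m\abs{Z} = m^t$. For a $t$-element set $U \subseteq [m]$, the word with $2$ on $U$ and $1$ elsewhere has checksum $h(1,\dots,1)+\sum_{i\in U}c_i$. Any two such words differ in at most $2t$ positions, so these sums are distinct.

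Fix $0<\eps\le1$. If $n$ is large and $\abs{G} \le m^t/\eps$, then Lemma~\ref{lem:fourier} gives $m^t < \eps\abs{G} \le m^t$, which is absurd. So $\abs{G} > m^t/\eps$ for all large $n$. The result follows because $V_q(n,t) = O(m^t)$ and $\eps$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:apps}]
For (a), let $v_1,\dots,v_n$ be the points, where we may assume $n \ge 2t+1$. The words $x \in \FF_q^n$ with $\sum_i x_i=0$ and $\sum_i x_iv_i=0$ form a linear code of distance $2t+2$ and size at least $q^{n-r-1}$. Theorem~\ref{t:main}(a) gives $n^{\rho_p(t)} = O(q^{r})$.

For (b), recall from~\cite{CRSS98} that an $[[n,k,2t+2]]$ stabilizer code is described by additive codes $S \subseteq S^\perp \subseteq \FF_4^n$ of sizes $2^{n-k}$ and $2^{n+k}$ such that every word of $S^\perp\setminus S$ has weight at least $2t+2$. Write $r=n-k$. We may assume that $r \le \rho_2(t)\log_2 n$. The words of $S$ of weight at most $2t+1$ lie in the span of at most $r$ of them, so they are all supported on one set $J$ of at most $(2t+1)r$ positions. The words of $S^\perp$ that vanish on $J$ therefore form an additive code of length $n-\abs{J} = (1-o(1))n$, distance $2t+2$, and index at most $2^r$. Theorem~\ref{t:main}(a) gives $n^{\rho_2(t)} = O(2^r)$.
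\end{proof}

\begin{rem}\label{r:sharp}
For $s \le 1/2$, the function $\phi_2(s)$ is the binary entropy of $s$, so $\rho_2(1) = 1/\phi_2(1/3) \approx 1.089$. By~\cite{KSS18}, there are $n=2^{(\phi_2(1/3)-o(1))r}$ triples $(a_i,b_i,c_i)$ of vectors in $\FF_2^r$ such that $a_i+b_j+c_k=0$ if and only if $i=j=k$. Define additive maps $h_i\colon \FF_4 \to \FF_2^r\times\FF_4$ by sending $1,\omega,\omega^2$ to $(a_i,1),(b_i,\omega),(c_i,\omega^2)$. Two nonzero elements of $\FF_4$ sum to zero only if they are equal, and three only if they are distinct. So the kernel of $h$ is an additive code of distance $4$ and size at least $4^n/n^{\rho_2(1)+o(1)}$, matching Theorem~\ref{t:main}(a). We do not claim that $\rho_p(t)$ is optimal for $t \ge 2$.
\end{rem}

\section{Monomial count estimates}\label{sec:estimates}

Fix a prime $p$. For real $D \ge 0$, let $M_r(D)$ be the number of $e \in \set{0,\dots,p-1}^r$ with $\abs{e} \le D$.

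\begin{lemma}\label{lem:monomials}
For every $s \ge 0$, we have $M_r(sr) \le p^{r\phi_p(s)}$.
\end{lemma}

\begin{proof}
For $0<u\le1$, we have $M_r(sr)\,u^{sr} \le \sum_e u^{\abs{e}} = (1+u+\dots+u^{p-1})^r$.
\end{proof}

\begin{lemma}\label{lem:phi}
For $0<s\le1$, we have
\[
\phi_p(s) \le s\log_p\frac{2e}{s}
\qquad\text{and}\qquad
\phi_p\paren{\frac{p-1-s}{2}} \le 1-\frac{s^2}{2(p-1)^2\log p}.
\]
The minimum in~\eqref{eq:rho} is attained, and there is $\gamma_p>0$, depending only on $p$, such that
\[
\rho_p(t) \ge t+\frac{\gamma_p}{t\log^2(2t)} \qquad\text{for all } t \ge 1.
\]
\end{lemma}

\begin{proof}
For the first inequality take $u=s/(1+s)$. Then
\[
\frac{1+u+\dots+u^{p-1}}{u^s} \le \frac{u^{-s}}{1-u} = (1+s)\paren{\frac{1+s}{s}}^s \le \paren{\frac{2e}{s}}^s.
\]
For the second take $u=e^{-\theta}$ with $\theta = 2s/(p-1)^2$. Using $\cosh y \le e^{y^2/2}$, we get
\[
\frac{1+u+\dots+u^{p-1}}{u^{(p-1-s)/2}}
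= e^{-\theta s/2}\sum_{j=0}^{p-1}\cosh\paren{\theta\paren{j-\frac{p-1}{2}}}
\le p\exp\paren{-\frac{\theta s}{2}+\frac{\theta^2(p-1)^2}{8}},
\]
and the last exponent equals $-s^2/(2(p-1)^2)$.

The function $\phi_p$ is a nonnegative infimum of affine functions, so it is concave and continuous on $(0,\infty)$. By the first inequality it is also continuous at $0$, where it vanishes. Thus the minimum in~\eqref{eq:rho} is attained.

Finally, take $s=1/(40t\log(2t))$. Then $\log(2e/s) \le 9\log(2t)$, so $\phi_p(s) \le 1/(2t)$. Hence
\[
\rho_p(t) \ge \min\set{2t,\ t+\frac{ts^2}{2(p-1)^2\log p}},
\]
which gives the last claim.
\end{proof}

\begin{rem}
For $t=2$ and $p=2$, the choice $s=0.109$ gives $1/\rho_2(2) < 0.497$. For $t=2$ and $p=3$, take $s=0.2$. The values $u=0.18$ and $u=0.86$ give $\phi_3(0.2)<0.488$ and $\phi_3(0.9)<0.994$, so $1/\rho_3(2)<0.497$ as well.
\end{rem}

\section{Induced matchings}\label{sec:proofs}

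Throughout this section $P$ and $R$ are the sets defined in~\eqref{eq:PR}.

\subsection{Induced matchings I}

We first show that any large set supports a polynomial of reduced degree that is nonzero on much of the set.

\begin{lemma}\label{lem:poly}
Let $0 \le s \le p-1$, and let $c_1,\dots,c_m \in \FF_p^r$ be distinct, with $m \ge 2M_r(sr)$. There is a polynomial $F \in \FF_p[x_1,\dots,x_r]$, of degree at most $p-1$ in each variable and total degree at most $(p-1-s)r$, that vanishes on $\FF_p^r \setminus \set{c_1,\dots,c_m}$ and is nonzero at $m/2$ or more of the $c_k$.
\end{lemma}

\begin{proof}
Consider the vectors $\lambda \in \FF_p^m$ such that
\begin{equation}\label{eq:moments}
\sum_{k=1}^m \lambda_k c_k^{\,e} = 0 \qquad\text{for all } e \in \set{0,\dots,p-1}^r \text{ with } \abs{e} \le sr.
\end{equation}
They form a subspace of dimension $D \ge m-M_r(sr) \ge m/2$. A subspace of dimension $D$ projects onto some $D$ coordinates, so we may choose $\lambda$ in it with at least $m/2$ nonzero entries. Let
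\[
Q(x,y) = \prod_{l=1}^r \paren{1-(x_l-y_l)^{p-1}} \qquad\text{and}\qquad F(x) = \sum_{k=1}^m \lambda_k Q(x,c_k).
\]
On $\FF_p^r\times\FF_p^r$, the polynomial $Q$ is the indicator of $x=y$. Hence $F(c_k)=\lambda_k$, and $F$ vanishes elsewhere. Every monomial $x^{e'}y^e$ of $Q$ has degree at most $p-1$ in each variable and satisfies $\abs{e'}+\abs{e} \le (p-1)r$. By~\eqref{eq:moments}, those with $\abs{e} \le sr$ contribute nothing to $F$. The others have $\abs{e'} < (p-1-s)r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rank}]
By Lemma~\ref{lem:monomials} we have $m \ge 2M_r(sr)$, so we may take $F$ as in Lemma~\ref{lem:poly}. We estimate the rank of the matrix $W=(F(y-x))_{x \in P,\,y \in R}$ over $\FF_p$ in two ways.

The entry in row $z+a_j$ and column $z'+b_i$ vanishes unless $z'+b_i-z-a_j=c_k$ for some $k$. By~\eqref{eq:induced} this requires $(z,j)=(z',i)$, and in that case the entry is $F(c_i)$. So $W$ is diagonal, and
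\[
\operatorname{rank} W \ge m\abs{Z}/2.
\]

The upper bound is the argument of Croot, Lev, and Pach~\cite{CLP17}. Let $D=(p-1-s)r/2$. Each monomial $x^ey^{e'}$ of $F(y-x)$ has degree at most $p-1$ in each variable, and it has $\abs{e} \le D$ or $\abs{e'} \le D$. Therefore
\[
F(y-x) = \sum_{\abs{e}\le D} x^e F_e(y) + \sum_{\abs{e}\le D} F'_e(x)\,y^e
\]
for suitable polynomials $F_e$ and $F'_e$. Each summand defines a matrix of rank at most $1$. By Lemma~\ref{lem:monomials},
\[
\operatorname{rank} W \le 2M_r(D) \le 2p^{r\phi_p((p-1-s)/2)}.
\]
Comparing the two estimates proves the lemma.
\end{proof}

\subsection{Induced matchings II}

Let $G$ be a finite abelian group. For $f\colon G \to \mathbb{R}$ and a character $\chi$ of $G$, write $\widehat f(\chi) = \EE_x f(x)\overline{\chi(x)}$, so that $\EE_x f(x)^2 = \sum_\chi \lvert\widehat f(\chi)\rvert^2$. In particular, for every nonempty $X \subseteq G$,
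\begin{equation}\label{eq:parseval}
\sum_\chi \abs{\EE_{x\in X}\chi(x)}^2 = \abs{G}/\abs{X}.
\end{equation}
Put
\[
\mu(\chi) = \EE_{k\in[m]}\chi(c_k) \qquad\text{and}\qquad \Delta(\eta) = \set{\chi : \abs{\mu(\chi)} \ge \eta}.
\]
The hypothesis on sums of $t$ elements is used only through the following estimate.

\begin{lemma}\label{lem:spectrum}
Under the hypotheses of Lemma~\ref{lem:fourier}, if $\eta>0$ and $m \ge 2t^2\eta^{-t}$, then $\abs{\Delta(\eta)} \le 4t^t\eps^{-1}\eta^{-2t}$.
\end{lemma}

\begin{proof}
Let $X$ be the set of the $\binom mt$ sums $\sum_{i\in U}c_i$. A uniformly random sequence of $t$ elements of $[m]$ has a repetition with probability at most $t^2/(2m)$, so $\abs{\mu(\chi)^t-\EE_{x\in X}\chi(x)} \le t^2/m \le \eta^t/2$. Thus every $\chi\in\Delta(\eta)$ contributes at least $\eta^{2t}/4$ to the sum in~\eqref{eq:parseval}. That sum is $\abs{G}/\binom mt \le t^t/\eps$.
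\end{proof}

We also need the usual pigeonhole construction of Bohr sets. Let $\Gamma$ be a set of characters and let $0<\delta\le1$. Cut the unit circle into at most $8/\delta$ arcs of length at most $\delta$, and classify each $x \in G$ by the arcs containing the values $\chi(x)$ for $\chi\in\Gamma$. Translating the largest class gives a set $X(\Gamma,\delta)$ that contains $0$ and satisfies
\begin{equation}\label{eq:bohr}
\abs{X(\Gamma,\delta)} \ge (\delta/8)^{\abs{\Gamma}}\abs{G}
\qquad\text{and}\qquad
\abs{\chi(x-x')-1} \le \delta \quad\text{for all } \chi\in\Gamma,\ x,x'\in X(\Gamma,\delta).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:fourier}]
Suppose for contradiction that $\abs{P}=\abs{R} \ge \eps\abs{G}$. For real functions $f,g$ on $G$, let
\begin{equation}\label{eq:Lambda}
\Lambda(f,g) = \EE_{k\in[m]}\EE_{x\in G} f(x)g(x+c_k) = \sum_\chi \overline{\widehat f(\chi)}\,\widehat g(\chi)\,\mu(\chi).
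\end{equation}
From now on, $f$ and $g$ are the indicator functions of $P$ and $R$. Since the matching is induced, $\Lambda(f,g) \le 1/m$. We will smooth $f$ and $g$ without changing $\Lambda$ by much, and then show that the matching edges make $\Lambda$ large.

Let $\kappa=\eps^2/200$ and $\Gamma_0=\emptyset$. For $0 \le \ell < \ceil{2/\kappa^2}$, define in turn
\begin{gather*}
\beta_\ell = (\kappa/8)^{\abs{\Gamma_\ell}}, \qquad
\eta_\ell = 10^{-4}\eps^2\beta_\ell, \qquad
X_\ell = X(\Delta(\eta_\ell),\eta_\ell),\\
\nu_\ell(\chi) = \abs{\EE_{x\in X_\ell}\chi(x)}^2, \qquad
\Gamma_{\ell+1} = \Gamma_\ell\cup\set{\chi : \nu_\ell(\chi)\ge\kappa}.
\end{gather*}
Suppose that $\abs{\Gamma_\ell}$ is bounded in terms of $t$ and $\eps$. Then so is $1/\eta_\ell$. For large $m$, so are $\abs{\Delta(\eta_\ell)}$ by Lemma~\ref{lem:spectrum}, $\abs{G}/\abs{X_\ell}$ by~\eqref{eq:bohr}, and $\abs{\Gamma_{\ell+1}}$ by~\eqref{eq:parseval}. By induction, every $\eta_\ell$ is bounded below by a positive constant depending only on $t$ and $\eps$. We may therefore assume that $1/m \le \eta_\ell$ for all $\ell$.

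Since $\sum_\chi(\lvert\widehat f(\chi)\rvert^2+\abs{\widehat g(\chi)}^2) \le 2$, there is an $\ell$ with
\begin{equation}\label{eq:gap}
\sum_{\chi\in\Gamma_{\ell+1}\setminus\Gamma_\ell}\paren{\lvert\widehat f(\chi)\rvert^2+\abs{\widehat g(\chi)}^2} \le \kappa^2.
\end{equation}
Fix it, and write $\beta,\eta,\nu$ for $\beta_\ell,\eta_\ell,\nu_\ell$. Let $f_1(x) = \EE_{u,u'\in X_\ell}f(x+u-u')$, and define $g_1$ from $g$ in the same way. These functions are nonnegative, and their Fourier transforms are $\nu\widehat f$ and $\nu\widehat g$.

\smallskip
\emph{Upper bound.} If $\chi\in\Delta(\eta)$, then $1-\eta\le\nu(\chi)\le1$ by~\eqref{eq:bohr}. Otherwise $\abs{\mu(\chi)}<\eta$. In both cases $(1-\nu(\chi)^2)\abs{\mu(\chi)} \le 2\eta$. By~\eqref{eq:Lambda} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:upper}
\Lambda(f_1,g_1) \le \Lambda(f,g)+2\eta \le 3\eta.
\end{equation}

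\smallskip
\emph{Lower bound.} Let $P'=\set{x\in P : f_1(x)<\eps/10}$ and $\theta=\abs{P'}/\abs{G}$. We have $f \ge 1_{P'}$, and $\nu$ is nonnegative and equals $1$ at the trivial character. Hence
\[
\frac{\eps\theta}{10} \ge \EE_x 1_{P'}(x)f_1(x) \ge \sum_\chi \nu(\chi)\lvert\widehat{1_{P'}}(\chi)\rvert^2 \ge \theta^2,
\]
and so $\abs{P'} \le \eps\abs{G}/10 \le \abs{P}/10$.

Let $B=X(\Gamma_\ell,\kappa)$, so that $\abs{B}\ge\beta\abs{G}$, and fix $y\in B$. Split the characters into $\Gamma_\ell$, $\Gamma_{\ell+1}\setminus\Gamma_\ell$, and the rest. Using~\eqref{eq:bohr}, \eqref{eq:gap}, and $\nu<\kappa$ on these three sets respectively, we obtain
\[
\EE_x\paren{f_1(x+y)-f_1(x)}^2 = \sum_\chi \nu(\chi)^2\lvert\widehat f(\chi)\rvert^2\abs{\chi(y)-1}^2 \le \kappa^2+4\kappa^2+4\kappa^2 .
\]
Thus $\abs{f_1(x+y)-f_1(x)}>\eps/20$ for at most $3600\kappa^2\eps^{-2}\abs{G} \le \abs{P}/10$ values of $x$. It follows that $f_1(z+a_i+y)\ge\eps/20$ for at least $4/5$ of the pairs $(z,i)\in Z\times[m]$. By the same argument, $g_1(z+b_i+y)\ge\eps/20$ for at least $4/5$ of the pairs. Both inequalities hold for at least $3/5$ of them.

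For each pair $(z,i)$, keeping only the terms with $x\in z+a_i+B$ gives
\[
\EE_x f_1(x)g_1(x+c_i) \ge \frac1{\abs{G}}\sum_{y\in B}f_1(z+a_i+y)\,g_1(z+b_i+y).
\]
Averaging over $(z,i)$, we find that
\[
\Lambda(f_1,g_1) \ge \beta\cdot\frac35\cdot\frac{\eps^2}{400} = 15\eta,
\]
which contradicts~\eqref{eq:upper}.
\end{proof}

\section{Counting codes with larger distances}\label{sec:count}

The lower bound $N_q(n,d) \ge 2^{A_q(n,d)}$ behind Conjecture~\ref{c:dmz} comes from deleting codewords. One can also move them. Morris and Saxton~\cite{MS16} used a similar kind of local freedom to produce many $C_6$-free graphs.

\begin{lemma}\label{lem:move}
For all $q \ge 2$ and $n,d \ge 1$, we have $N_q(n,d) \ge n^{A_q(n,d+2)}$.
\end{lemma}

\begin{proof}
Take a largest code of distance $d+2$, and change one position in each codeword. There are at least $n$ choices for each codeword, and the result has distance $d$. The balls of radius $1$ around the original codewords are disjoint, so different choices give different codes.
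\end{proof}

It remains to see that raising the distance by $2$ is usually cheap. This follows by averaging, without knowing the order of $A_q(n,d)$. We use the shortening inequality
\begin{equation}\label{eq:shorten}
A_q(n+1,d) \le qA_q(n,d),
\end{equation}
obtained by sorting the codewords according to their last letter.

\begin{proof}[Proof of Theorem~\ref{t:main}]
For (a), let $d_n=\ceil{\delta n}$ and $g(n)=n-\log_qA_q(n,d_n)$. Then $0\le g(n)\le n$, and $g$ is nondecreasing by~\eqref{eq:shorten}. Let $j=\ceil{2/\delta}$, so that $d_{n+j}\ge d_n+2$. For every positive integer $X$,
\[
\sum_{n=1}^X\paren{g(n+j)-g(n)} \le j(X+j),
\]
and the terms are nonnegative. So $g(n+j)-g(n)\le j/\eps$ for all but at most $\eps(X+j)$ values of $n\le X$. For each such $n$, applying~\eqref{eq:shorten} $j$ times gives
\[
A_q(n,d_n+2) \ge q^{-j}A_q(n+j,d_{n+j}) = q^{n-g(n+j)} \ge q^{-j/\eps}A_q(n,d_n).
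\]
Lemma~\ref{lem:move} now proves (a) with $\gamma=q^{-j/\eps}$.

For (b), the balls of radius $2k$ around a maximal code of distance $2k+1$ cover $\Sigma^n$, so $A_q(n,2k+1)\ge q^n/V_q(n,2k)$. Since $A_q(n,1)=q^n$ and $V_q(n,2k)\le(eqn/(2k))^{2k}$, we have
\[
\prod_{i=1}^{k}\frac{A_q(n,2i+1)}{A_q(n,2i-1)} \ge \paren{\frac{2k}{eqn}}^{2k}.
\]
Hence some odd $d<2k$ satisfies $A_q(n,d+2)\ge(2k/(eqn))^2A_q(n,d)$, and Lemma~\ref{lem:move} completes the proof.
\end{proof}

\end{document}
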